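# Proper fibrations and the Oka principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a proper holomorphic map is a fibration in Lárusson's intermediate model structure if and only if it is a fibration in the projective structure. Thus, for proper maps, the Oka principle with neither interpolation nor approximation implies the full Oka principle. The proof has two parts. First, a compact complex manifold is Oka if every continuous map from a Stein manifold into it is homotopic to a holomorphic map. This answers a question of Forstnerič. Second, a proper submersion is Oka if every point of its source lies in the regular image of a local family of entire maps into the fibres. Both results fail without properness.

## 1. Introduction

Lárusson [L] embedded the category of complex manifolds into a category of prestacks and identified the holomorphic maps that are fibrations in two model structures on it. The projective fibrations are the weakly Oka maps. For these, holomorphic and continuous liftings of a map from a Stein manifold $S$ form spaces of the same weak homotopy type. The main result of [L] is that the intermediate fibrations are the Oka maps. For these, the same holds with interpolation on every closed complex submanifold of $S$. The two classes differ: the disc is weakly Oka but not Oka.

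The description of the intermediate fibrations has since been simplified twice. Forstnerič [F1] showed that parameters may be omitted if approximation and interpolation are retained. Kusakabe [K2] showed that it suffices to find dominating sprays over maps from convex sets of all dimensions. For manifolds, An, Du, Guo, Wang and Xie [A], building on [O], have recently shown that dominability at each point is enough. Their method changes coordinates in the source, which is not permitted in a lifting problem.

All these criteria prescribe the behaviour of a holomorphic map on some part of its domain. The weak Oka property prescribes nothing of the kind. Campana and Winkelmann [CW] proved that a projective manifold is special if every continuous map from a Stein manifold into it is homotopic to a holomorphic map. Forstnerič [F3, §3.1] asked whether such a manifold must be Oka.

The main result of this paper (Theorem 16) is that *a proper holomorphic map is an intermediate fibration if and only if it is a projective fibration*. It rests on two theorems. Theorem 5 answers Forstnerič's question affirmatively for all compact complex manifolds, projective or not. Theorem 13 extends the dominability criterion of [A] from manifolds to proper submersions. Examples in Section 17 show that properness cannot be dropped.

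For the first theorem, we realize a compact manifold as a retract of a Stein manifold that receives many entire maps. A holomorphic map homotopic to the retraction must be surjective, and it carries the entire maps along. For the second, we separate the source variable from the base variable. A map into the total space is written as a holomorphic family of sections over a fixed ball, evaluated along a graph. The parameter of such a family may be changed freely, so the results of [A] can be brought to bear on it.

## 2. Definitions and background

Manifolds are second countable, and spaces of maps carry the compact-open topology. We write $\mathbb B^n$ for the open unit ball in $\mathbb C^n$.

A holomorphic map $f:X\to Y$ is a *pointwise fibration* if $\mathcal O(S,X)\to\mathcal O(S,Y)$ is a Serre fibration for every Stein manifold $S$. It is *weakly Oka* if, in addition, the inclusion
$$\mathcal O(S,X)\hookrightarrow\{h\in\mathcal C(S,X): f\circ h\text{ is holomorphic}\}$$
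is always a weak equivalence. It is *Oka* if it is a Serre fibration and satisfies the parametric Oka principle with interpolation [L, §16]. By [L, Theorem 11 and Corollary 20], the weakly Oka maps are the holomorphic projective fibrations, and the Oka maps are the holomorphic intermediate fibrations. Oka maps are weakly Oka.

A manifold $X$ is Oka if its map to a point is Oka. Equivalently, holomorphic maps to $X$ from neighbourhoods of compact convex sets in Euclidean spaces can be approximated on those sets by entire maps [F2, Chapter 5]. We say that $X$ has the *basic Oka property* if every continuous map from a Stein manifold to $X$ is homotopic to a holomorphic map. No interpolation, approximation or parameters are involved here.

An $n$-dimensional manifold is *dominable at $x$* if some holomorphic map from $\mathbb C^n$ into it is locally biholomorphic at a preimage of $x$. An Oka manifold is dominable at every point, as one sees by approximating a chart.

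A submersion $f:X\to Y$ with $n$-dimensional fibres is *locally dominable* if the following holds for every $x\in X$. There are a neighbourhood $U$ of $f(x)$ and a holomorphic map $G:U\times\mathbb C^n\to X$ over $U$ that is locally biholomorphic at a preimage of $x$. Here and below, "over $U$" means commuting with the projections to $U$.

Besides standard Stein theory, we use four results.

**(A)** [A, Theorems 1.4 and 1.8] A complex manifold of dimension $n\geq1$ is Oka if it is dominable at every point outside a set of $(2n-1)$-dimensional Hausdorff measure zero.

**(B)** [K2, Theorem 1.3] Let $f:X\to Y$ be a holomorphic submersion and a Serre fibration. Suppose that $Y$ has an open cover with the following property. Whenever $h$ is a holomorphic map to $X$ from a neighbourhood of a compact convex set $K\subset\mathbb C^m$, and $f(h(K))$ lies in a member of the cover, there is a dominating spray over $h$. This means a holomorphic map $s(z,v)\in X$, for $z$ near $K$ and $v$ in a Euclidean space, such that $s(z,0)=h(z)$, $f(s(z,v))=f(h(z))$, and $\partial_vs(z,0)$ maps onto $\ker df$. Then $f$ is Oka.

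**(C)** [DF, Theorem 1.1] A holomorphic map from a neighbourhood of a closed ball in $\mathbb C^n$ to a Stein manifold of dimension at least $2n$ can be approximated, uniformly on compact subsets of the open ball, by proper holomorphic maps of the open ball.

**(D)** [FR, Theorem 15] Let $N\geq 2n+1$, let $D\subset\mathbb C^N$ be compact and polynomially convex, and let $K\subset\mathbb C^n$ be a closed ball. A holomorphic map $g$ from a neighbourhood of $K$ to $\mathbb C^N$ with $g(\partial K)\cap D=\varnothing$ can be approximated on $K$ by proper holomorphic embeddings $G:\mathbb C^n\to\mathbb C^N$ with $G(\mathbb C^n\setminus K)\cap D=\varnothing$.

## 3. Compact manifolds

We shall apply the basic Oka property to a single, carefully chosen Stein source, as Campana and Winkelmann did with a different source in [CW]. Guo, Kusakabe and Wang [GKW] realize the homotopy type of every manifold by an Oka manifold, but they leave open the existence of Stein realizations. The following substitute is enough for us.

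**4. Proposition.** *Let $X$ be a compact connected smooth manifold and let $n\geq1$. There is a Stein domain $Z$ in some $\mathbb C^N$ that contains $X$ as a topological retract and has the following property. Every holomorphic map from a neighbourhood of $\overline{\mathbb B}^n$ to $Z$ can be approximated on $\overline{\mathbb B}^n$ by holomorphic maps $\mathbb C^n\to Z$.*

*Proof.* Embed $X$ smoothly in $\mathbb R^N\subset\mathbb C^N$, with $N\geq2n+1$. Call $(D,\varphi)$ a *stage* if $D$ is a compact polynomially convex neighbourhood of $X$ and $\varphi$ is a continuous retraction of an open neighbourhood of $D$ onto $X$. A stage $(D',\varphi')$ *extends* it if $D\subset\operatorname{int}D'$ and $\varphi'=\varphi$ on $D$. Compact subsets of $\mathbb R^N$ are polynomially convex, and a polynomially convex compact set has arbitrarily small compact polynomially convex neighbourhoods. Hence stages exist, and every stage has an extension. Write $K_r=r\overline{\mathbb B}^n$.

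Let $(D,\varphi)$ be a stage, and let $g$ be holomorphic near $K_r$ with $g(K_r)\subset\operatorname{int}D$. We claim that there are an extension $(D',\varphi')$ and an entire map $G$, as close to $g$ on $K_r$ as we please, with $G(K_{r+1})\subset\operatorname{int}D'$.

Choose a Stein neighbourhood $U$ of $D$ in the domain of $\varphi$. By (C), we can approximate $g$ on $K_r$ by a proper holomorphic map $g_1$ from a slightly larger open ball to $U$. For some $s>r$, the map $g_1$ is defined near $K_s$ and $g_1(\partial K_s)$ misses $D$. By (D), we can approximate $g_1$ on $K_s$ by a proper holomorphic embedding $G:\mathbb C^n\to\mathbb C^N$ with
$$G(K_s)\subset U,\qquad G^{-1}(D)\subset K_s .$$
Let $\Sigma=G(\mathbb C^n)$ and let $\rho:\mathbb C^n\to K_s$ be the radial retraction. The maps $\varphi$ on $D$ and $\varphi\circ G\circ\rho\circ G^{-1}$ on $\Sigma$ agree on $D\cap\Sigma$. They therefore define a continuous map $\varphi':D\cup\Sigma\to X$.

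Take a closed ball $L\subset\mathbb C^N$ containing $D$ and $G(K_{r+1})$. The set $C=D\cup(\Sigma\cap L)$ is polynomially convex. Indeed, its hull lies in $L$. If $p\notin D\cup\Sigma$, choose entire functions $u,w$ with $u(p)=w(p)=1$, $u=0$ on $\Sigma$, and $|w|<1$ on $D$. Then $uw^k$ separates $p$ from $C$ for large $k$.

Since $X$ is an absolute neighbourhood retract, $\varphi'|_C$ extends continuously to a neighbourhood of $C$. Taking for $D'$ a small compact polynomially convex neighbourhood of $C$ proves the claim.

Now consider the triples $(P,r,j)$, where $P:\mathbb C^n\to\mathbb C^N$ is a polynomial map with Gaussian rational coefficients and $r,j$ are positive integers. List them so that each occurs infinitely often. Construct successive stages $(D_k,\varphi_k)$ as follows. If the $k$-th triple satisfies $P(K_r)\subset\operatorname{int}D_k$, apply the claim to $P$ with error less than $1/j$. Otherwise take any extension.

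The union $Z$ of the $D_k$ is open and retracts onto $X$. It contains the polynomial hull of each of its compact subsets, so it is Stein. Replace $Z$ by its component containing $X$.

Let $r$ be a positive integer. A holomorphic map to $Z$ defined near $K_r$ can be approximated on $K_r$ by one of the maps $P$. Hence it can be approximated by a holomorphic map to $Z$ defined near $K_{r+1}$. Iterate this, starting with $r=1$. Choose the errors so that the total later change on each $K_r$ is less than the distance from the current image of $K_r$ to $\mathbb C^N\setminus Z$. The limit is the required entire map into $Z$. ∎

**5. Theorem.** *A compact complex manifold with the basic Oka property is Oka.*

*Proof.* We may assume that the manifold $X$ is connected, of dimension $n\geq1$. Take $Z$ as in Proposition 4, and let $F:Z\to X$ be a holomorphic map homotopic to the retraction. The restriction of $F$ to the copy of $X$ in $Z$ has degree one, so $F$ is surjective.

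Let $C\subset Z$ be the analytic set where $dF$ has rank less than $n$. It is a countable union of locally closed complex submanifolds on each of which $F$ has constant rank, at most $n-1$. By the rank theorem, $F(C)$ lies in a countable union of locally closed complex submanifolds of dimension at most $n-1$. Thus its $(2n-1)$-dimensional Hausdorff measure is zero.

Let $x\in X\setminus F(C)$. Then $x=F(z)$ for some $z\notin C$. Choose a holomorphic map $g$ from a neighbourhood of $\overline{\mathbb B}^n$ to $Z$ such that $g(0)=z$ and $F\circ g$ is locally biholomorphic at $0$. If $G:\mathbb C^n\to Z$ approximates $g$ well enough, then $F\circ G$ is locally biholomorphic at a preimage of $x$. So $X$ is dominable at $x$, and (A) completes the proof. ∎

## 6. Attaching Euclidean spaces

The following gluing device comes from [GKW, §3], where it is applied to convex subsets of a Euclidean space. Let a complex manifold $V$ be the union of Stein open sets $V_1,\dots,V_p$. Suppose that each $V_j$ is identified with an open subset of a complex manifold $E_j$. Choose proper holomorphic maps $h_j:V_j\to\mathbb C^s$ and put $H_j=(h_j,jh_j):V_j\to\mathbb C^q$, where $q=2s$. Glue the manifolds $W_j=E_j\times\mathbb C^q$ by the rule
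$$W_i\ni(x,w)\sim(x,\,w+H_i(x)-H_j(x))\in W_j,\qquad x\in V_i\cap V_j,\quad i\neq j.$$

The quotient $W$ is Hausdorff. Indeed, suppose that $(x_\nu,w_\nu)$ converges in $W_i$ and that its image converges in $W_j$. Then $H_i-H_j$ is bounded on the sequence $(x_\nu)$, and hence so are $h_i$ and $h_j$. The sequence therefore stays in compact subsets of both $V_i$ and $V_j$, so the two limits are identified.

Thus $W$ is a complex manifold covered by the open sets $W_j$, with $W_i\cap W_j=(V_i\cap V_j)\times\mathbb C^q$ for $i\neq j$. The union $W^\circ$ of the sets $V_j\times\mathbb C^q$ is open in $W$ and is a principal $\mathbb C^q$-bundle over $V$. By Cartan's Theorem B, every holomorphic map from a Stein manifold to $V$ lifts to $W^\circ$.

Our first use of this construction turns (A) into a statement about the source alone.

**7. Lemma.** *Let a compact convex set $K\subset\mathbb C^N$ be covered by open balls $V_1,\dots,V_p$. There are an entire map $\psi:\mathbb C^N\to\mathbb C^N$, arbitrarily close to the identity on $K$, and an open cover $U_0,U^1,\dots,U^p$ of $\mathbb C^N$, such that $U^1,\dots,U^p$ are pairwise disjoint and*
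$$K\subset U_0,\qquad \psi(U_0)\subset V_1\cup\dots\cup V_p,\qquad \psi(U_0\cap U^j)\subset V_j .$$

*Proof.* Form $W$ with all $E_j=\mathbb C^N$. It is covered by copies of $\mathbb C^{N+q}$, so it is Oka by (A). The projections $W_j\to\mathbb C^N$ define a holomorphic map $W\to\mathbb C^N$. Lift the inclusion of a convex neighbourhood of $K$ to $W^\circ$, and approximate the lifting on $K$ by an entire map $\Psi:\mathbb C^N\to W$. Let $\psi$ be its projection to $\mathbb C^N$, and put $U_0=\Psi^{-1}(W^\circ)$.

The sets $W_j\setminus W^\circ$ are disjoint and cover $W\setminus W^\circ$. Each is closed, being the complement of $W^\circ\cup\bigcup_{i\neq j}W_i$. Choose disjoint open neighbourhoods $U^j\subset\Psi^{-1}(W_j)$ of their preimages. The last inclusion in the statement holds because $W^\circ\cap W_j=V_j\times\mathbb C^q$. ∎

## 8. Gluing

Let $B_r$ be the ball of radius $r$ centred at the origin of $\mathbb C^l$. In this section, $W\to B_r$ is any holomorphic submersion with $d$-dimensional fibres. Consider a holomorphic map $\sigma(x,b,v)\in W$ over the base, with $b\in B_r$ and $v\in\mathbb C^d$. We call it *regular* at a point if $\partial_v\sigma$ is there an isomorphism onto the tangent space of the fibre.

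Let $D\subset\mathbb C^N$ be open and convex, and let $H:D\times B_r\to W$ be holomorphic over $B_r$. Near any compact subset of its domain, $H$ has a *local spray*. This is a holomorphic map $F(x,b,v)$ over the base, defined for small $v$, which equals $H$ and is regular at $v=0$. To obtain it, trivialize the vertical tangent bundle along the graph of $H$, extend the frame to a Stein neighbourhood of the graph (Siu's theorem), and compose the flows.

The next lemma is a variant of the usual gluing of sprays by the implicit function theorem; compare [F2, §5.9]. Its estimates do not depend on the size of the approximating maps away from the overlap.

**9. Lemma.** *Let $\Omega\subset\mathbb C^N$ be a bounded convex domain with smooth strongly pseudoconvex boundary. Let $U_i'\Subset U_i$, $i=0,1$, be open sets with $\overline\Omega\subset U_0'\cup U_1'$, and put $\Omega_i=\Omega\cap U_i'$. Let*
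$$\sigma_0:U_0\times B_r\times\eta\mathbb B^d\to W,\qquad \sigma_1:U_1\times B_r\times\mathbb C^d\to W$$
*be holomorphic over $B_r$. Suppose that on $(U_0\cap U_1)\times B_r$ we have*
$$\sigma_0(x,b,0)=\sigma_1(x,b,\phi(x,b))$$
*for a holomorphic map $\phi$, with $\sigma_0$ and $\sigma_1$ regular at these points. Suppose also that holomorphic maps $\phi_\nu:U_1\times B_r\to\mathbb C^d$ converge to $\phi$ locally uniformly on $(U_0\cap U_1)\times B_r$.*

*Let $r'<r$. For large $\nu$ there are holomorphic maps $a_i^\nu:\Omega_i\times B_{r'}\to\mathbb C^d$, tending uniformly to $0$, such that $\sigma_0(\cdot,\cdot,a_0^\nu)$ and $\sigma_1(\cdot,\cdot,\phi_\nu+a_1^\nu)$ together define a holomorphic map $\Omega\times B_{r'}\to W$. If $g:\Omega\to B_{r'}$ is holomorphic and $\phi_\nu=\phi$ on its graph over the overlap, then the $a_i^\nu$ may be chosen to vanish on the graph.*

*Proof.* Put $\Omega_{01}=\Omega_0\cap\Omega_1$. Near the closure of $\Omega_{01}\times B_{r'}$ and for small $v$, the equation
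$$\sigma_0(x,b,v)=\sigma_1\bigl(x,b,\phi(x,b)+\gamma(x,b,v)\bigr)$$
defines a holomorphic map $\gamma$ with $\gamma(x,b,0)=0$. The matrix $J=\partial_v\gamma(\cdot,\cdot,0)$ is defined, holomorphic and invertible on all of $(U_0\cap U_1)\times B_r$. We must solve
$$T(a_0,a_1):=\gamma(\cdot,\cdot,a_0)-a_1=\phi_\nu-\phi .$$

Regard $T$ as a map from a neighbourhood of $0$ in $H^\infty(\Omega_0\times B_{r'})^d\times H^\infty(\Omega_1\times B_{r'})^d$ to $H^\infty(\Omega_{01}\times B_{r'})^d$. It is continuously differentiable by the Cauchy estimates, and $T(0)=0$. The right-hand side tends to $0$. By the surjective mapping theorem in Banach spaces, it suffices to show that the differential $(a_0,a_1)\mapsto Ja_0-a_1$ is onto.

The matrix $J$ defines a holomorphic vector bundle on $(U_0\cup U_1)\times B_r$. By Grauert's theorem, this bundle is trivial on the product of $B_r$ and a convex neighbourhood of $\overline\Omega$. So $J=J_1^{-1}J_0$, with $J_i^{\pm1}$ bounded and holomorphic on $\Omega_i\times B_{r'}$. It remains to solve $a_0-a_1=e$ for a given bounded holomorphic map $e$.

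Choose a smooth function $\chi$ on $\mathbb C^N$ that equals $0$ near $\overline\Omega\setminus U_1'$ and $1$ near $\overline\Omega\setminus U_0'$. For each $b$, the form $e(\cdot,b)\,\bar\partial\chi$, extended by zero, is bounded and $\bar\partial$-closed on $\Omega$. Apply a linear solution operator for $\bar\partial$ on $\Omega$ that is bounded in the supremum norm [HL]. The resulting solution $u(x,b)$ is bounded and holomorphic in $b$. Put $a_0=\chi e-u$ and $a_1=(\chi-1)e-u$.

For the last assertion, work in the closed subspaces of maps that vanish on the graph of $g$. These are respected by $T$. If $e$ vanishes on the graph, then $a_0(x,g(x))$ and $a_1(x,g(x))$ together define a bounded holomorphic map on $\Omega$. Subtract it from both $a_0$ and $a_1$. ∎

## 10. Families of sections

From here through Lemma 12, let $\pi:W\to B_\rho$ be a holomorphic map such that $W$ is covered by open sets $W_j$, each biholomorphic over $B_\rho$ to $B_\rho\times\mathbb C^d$. Fix a complete metric on $W$.

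For $r\leq\rho$ we define sets $M_k(r)$ of holomorphic sections of $\pi$ over $B_r$, by induction on $k$.

- $M_0(r)$ consists of the sections whose image lies in a single $W_j$.
- A *$k$-family* on $D\times B_r$, where $D$ is a convex open subset of a Euclidean space, is a holomorphic map $H:D\times B_r\to W$ such that $H(x,\cdot)\in M_k(r)$ for every $x\in D$.
- $M_{k+1}(r)$ consists of the sections $b\mapsto H(\beta(b),b)$, where $H$ is a $k$-family on some $D\times B_r$ and $\beta:B_r\to D$ is holomorphic.

Restriction to a smaller ball preserves each of these classes.

**11. Proposition.** *The following statements hold for all $k\geq0$ and $r'<r\leq\rho$.*

$(a_k)$ *For every $s\in M_k(r)$ there is a holomorphic map $\sigma:B_{r'}\times\mathbb C^d\to W$ over $B_{r'}$ that equals $s$ and is regular at $v=0$, with the following property. If $r''\leq r'$ and $\beta:B_{r''}\to\mathbb C^d$ is holomorphic, then $b\mapsto\sigma(b,\beta(b))$ lies in $M_k(r'')$.*

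$(b_k)$ *Let $H$ be a $k$-family on $D\times B_r$ and let $K\subset D$ be compact and convex. There are a convex open set $D'$ with $K\subset D'\subset D$, and a holomorphic map $H':D'\times B_{r'}\times\mathbb C^d\to W$ over $B_{r'}$ that equals $H$ and is regular at $v=0$, with the following property. If $r''\leq r'$ and $(\beta_1,\beta_2):B_{r''}\to D'\times\mathbb C^d$ is holomorphic, then $b\mapsto H'(\beta_1(b),b,\beta_2(b))$ lies in $M_{k+1}(r'')$.*

*Proof.* Translation in $W_j$ gives $(a_0)$. To deduce $(a_{k+1})$ from $(b_k)$, write $s(b)=H(\beta(b),b)$. Take for $K$ the convex hull of $\beta(\overline B_{r'})$, and put $\sigma(b,v)=H'(\beta(b),b,v)$.

It remains to deduce $(b_k)$ from $(a_k)$. Let $H$ be a $k$-family on $D\times B_r$, with $D\subset\mathbb C^N$.

*Step 1: stability.* For every compact $Q\subset D$ there is $\epsilon>0$ with the following property. A holomorphic section over $B_{r'}$ lies in $M_k(r')$ if it is uniformly $\epsilon$-close to $H(x,\cdot)$ for some $x\in Q$.

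To see this, apply $(a_k)$ to $H(x,\cdot)$ with a radius between $r'$ and $r$. The resulting map $\sigma$ is biholomorphic near $\overline B_{r'}\times\{0\}$. So every section close to $H(x,\cdot)$ has the form $\sigma(\cdot,\beta)$ and lies in $M_k(r')$. The compactness of $Q$ gives a uniform $\epsilon$.

*Step 2: extension to a ball.* Let $K\subset D$ be compact and convex, and let $\Omega\subset\mathbb C^N$ be an open ball containing $K$. We show that $H$ can be approximated uniformly on $K\times B_{r'}$ by $k$-families on $\Omega\times B_{r'}$.

Fix $r'<r_1<r_2<r$. By $(a_k)$ with the radius $r_2$, and by compactness, we can cover $K$ by finitely many balls $V_j\Subset D$ such that
$$H(x,b)=\sigma^j(b,\phi^j(x,b))\qquad\text{on }V_j\times B_{r_1}.$$
Here $\sigma^j$ is as in $(a_k)$, $\phi^j$ is holomorphic, and $\sigma^j$ is regular along $\phi^j$. Choose polynomial maps $P^j_\nu$ converging to $\phi^j$ locally uniformly on $V_j\times B_{r_1}$. Let $Q=\bigcup\overline V_j$, and let $F$ be a local spray for $H$ near $Q\times\overline B_{r_1}$.

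Take $\psi,U_0,U^j$ from Lemma 7 and put $U_1=\bigcup U^j$. Define $\sigma_0(x,b,v)=F(\psi(x),b,v)$ for $x\in U_0$. For $x\in U^j$, define
$$\sigma_1(x,b,v)=\sigma^j(b,v),\qquad \phi_\nu(x,b)=P^j_\nu(\psi(x),b).$$
Since $\psi(U_0\cap U^j)\subset V_j$, Lemma 9 applies with $\phi=\phi^j(\psi(x),b)$ on $U_0\cap U^j$. We may take $K\subset U_0'$. We obtain a holomorphic map $\tilde H:\Omega\times B_{r'}\to W$.

For $x\in\Omega_1$, the section $\tilde H(x,\cdot)$ has the form $\sigma^j(\cdot,\beta)$, so it lies in $M_k(r')$. For $x\in\Omega_0$, it is uniformly close to $H(\psi(x),\cdot)$, so it lies in $M_k(r')$ by Step 1 when $\nu$ is large. Finally, $\tilde H$ approximates $H$ on $K\times B_{r'}$, because $\psi$ is close to the identity on $K$.

*Step 3: entire families.* Apply Step 2 repeatedly, with balls exhausting $\mathbb C^N$ and radii decreasing to $r'$. At each stage, require the sum of all later errors on the current compact set to be less than the number $\epsilon$ given by Step 1. The limit is a $k$-family on $\mathbb C^N\times B_{r'}$ that approximates $H$ on $K\times B_{r'}$.

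*Step 4: the spray.* Fix $r'<r_1<r_2<r$ and convex open sets $D',D_1$ with $K\subset D'\Subset D_1\Subset D$. Let $F$ be a local spray for $H$ near $\overline D_1\times\overline B_{r_2}$. By Step 1, for small $\eta$, $F$ is a $k$-family over $B_{r_2}$ with parameter $(x,v)\in D_1\times\eta\mathbb B^d$. By Step 3, we can approximate it on any compact set of parameters by a $k$-family $\tilde F$ over $B_{r_1}$ with parameter $(x,v)\in\mathbb C^{N+d}$.

The implicit function theorem gives a small holomorphic map $\alpha:D'\times B_{r'}\to\mathbb C^d$ with $\tilde F(x,b,\alpha(x,b))=H(x,b)$, and $\tilde F$ is regular at these points. Put
$$H'(x,b,v)=\tilde F(x,b,\alpha(x,b)+v).$$
The last property in $(b_k)$ holds by the definition of $M_{k+1}$. ∎

The next lemma removes one antiholomorphic variable from a family of sections, without disturbing its values along a graph. The use of Runge approximation between parallel real hyperplanes follows an idea of Kusakabe [K1].

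**12. Lemma.** *Let $C\subset\mathbb C^N$ be compact and convex, let $\zeta$ be a complex linear function on $\mathbb C^N$, and put*
$$\lambda=\operatorname{Re}\zeta,\qquad C^\lambda=\{(x,\lambda(x)):x\in C\}\subset\mathbb C^{N+1}.$$
*Let $h$ be a holomorphic map from a neighbourhood of $C$ to $W$, and put $g=\pi\circ h$. Suppose that $g(C)\subset B_{r'}$, where $r'<r\leq\rho$. Let $\Theta$ be a $k$-family over $B_r$, with parameter $(x,\xi)$ in a neighbourhood of $C^\lambda$, such that*
$$\Theta(x,\xi,g(x))=h(x).$$
*Then there is a $(k+1)$-family $\Phi$ over $B_{r'}$, with parameter $x$ in a neighbourhood of $C$, such that $\Phi(x,g(x))=h(x)$.*

*Proof.* Fix $r'<r_1<r_2<r$. Apply $(b_k)$ to $\Theta$ and $C^\lambda$, obtaining $\Theta'$ on $D'\times B_{r_2}\times\mathbb C^d$. Choose a bounded convex neighbourhood $U$ of $C$ with $g(\overline U)\subset B_{r'}$, so small that $D'$ contains the compact set
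$$\{(x,c):x\in\overline U,\ c\in\mathbb R,\ |c-\lambda(x)|\leq\delta_0\}$$
for some $\delta_0>0$. Let $\delta>0$ be small, and put $c_j=j\delta$ for $j\in\mathbb Z$.

By uniform continuity and the regularity of $\Theta'$, there are small holomorphic maps $\alpha_j$ with
$$\Theta(x,c_{j+1},b)=\Theta'(x,c_j,b,\alpha_j(x,b))$$
for $x\in U$, $c_j<\lambda(x)<c_{j+1}$ and $b\in B_{r_1}$. Moreover, $\Theta'$ is regular at these points. By the uniqueness of small solutions, $\alpha_j(x,g(x))=0$.

Let $U_0$ be the disjoint union of the sets $\{x\in U:|\lambda(x)-c_j|<\delta/4\}$. Let $U_1$ be the disjoint union of the sets $\{x\in U:c_j<\lambda(x)<c_{j+1}\}$. Only finitely many of these sets are nonempty. On the $j$-th piece of $U_i$, put
$$\sigma_i(x,b,v)=\Theta'(x,c_j,b,v).$$
In the $j$-th piece of $U_1$, the overlap has a left part and a right part. The hypothesis of Lemma 9 on $\sigma_0$ and $\sigma_1$ holds with $\phi=0$ on the left part and $\phi=\alpha_j$ on the right part.

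By Runge's theorem, there are polynomials $\chi_{j,\nu}$ in one variable that converge locally uniformly to $0$ on the strip $c_j<\operatorname{Re}\zeta<c_j+\delta/4$, and to $1$ on the strip $c_{j+1}-\delta/4<\operatorname{Re}\zeta<c_{j+1}$. On the $j$-th piece of $U_1$, put
$$\phi_\nu(x,b)=\chi_{j,\nu}(\zeta(x))\,\alpha_j(x,b).$$
Both $\phi$ and $\phi_\nu$ vanish on the graph of $g$.

Choose $\Omega$ as in Lemma 9 with $C\subset\Omega\Subset U$. That lemma gives a holomorphic map $\Phi:\Omega\times B_{r'}\to W$. Each section $\Phi(x,\cdot)$ has the form $\Theta'(x,c_j,\cdot,\beta)$ with $\beta(g(x))=0$. It therefore lies in $M_{k+1}(r')$ and takes the value $h(x)$ at $g(x)$. ∎

We can now prove the local criterion.

**13. Theorem.** *A proper, locally dominable holomorphic submersion is Oka.*

*Proof.* Let $f:X\to Y$ be such a map. It is a Serre fibration by Ehresmann's theorem. We verify the hypothesis of (B) near a given point of $Y$, which we take as the origin of local coordinates. Let $n$ be the fibre dimension.

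The fibre over $0$ is compact and $f$ is proper. So for some $\rho>0$ there are finitely many holomorphic maps $G_j:B_\rho\times\mathbb C^n\to X$ over $B_\rho$ with the following properties. Each $G_j$ takes $B_\rho\times\mathbb B^n$ biholomorphically onto an open set $V_j$, and these sets cover $V=f^{-1}(B_\rho)$.

Apply the construction of Section 6 with $E_j=B_\rho\times\mathbb C^n$. The maps $G_j$ induce a holomorphic map $\kappa:W\to V$, which restricts to the bundle projection on $W^\circ$. The map $\pi=f\circ\kappa$ is of the kind considered in Section 10, with $d=n+q$.

Next we construct short sections through all points over a fixed ball. Let $\overline V$ denote $V$ with the conjugate complex structure. The diagonal in $\overline V\times V$ is closed and totally real, so it has a Stein neighbourhood. By Theorem B, the coordinate vector fields of $B_\rho$ lift to holomorphic vector fields on this neighbourhood, tangent to the second factor. Composing their flows gives a holomorphic map $\tau(x',x,t)\in V$ with
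$$\tau(x',x,0)=x,\qquad f(\tau(x',x,t))=f(x)+t .$$
It is defined for $t\in B_{2r}$, where $r>0$ is small, and for $(x',x)$ near the compact part of the diagonal over $\overline B_{\rho/2}$. Shrinking this neighbourhood and $r$, we may assume that $r<\rho/2$ and that each set $\tau(x',x,B_{2r})$ lies in a single $V_j$. We claim that $B_r$ has the property required in (B).

Let $h$ be a holomorphic map to $X$ from a neighbourhood of a compact convex set $K\subset\mathbb C^m$. Put $g=f\circ h$, and suppose that $g(K)\subset B_r$. Choose $r'<r$ with $g(K)\subset B_{r'}$. Lift $h$ to a holomorphic map $\tilde h$ into $W^\circ$.

For $(z,\xi)$ in a convex neighbourhood of $K_0=\{(z,\operatorname{Re}z):z\in K\}\subset\mathbb C^{2m}$, and for $b\in B_r$, consider
$$\tau\bigl(h(\overline{2\xi-z}),\,h(z),\,b-g(z)\bigr).$$
The first argument is a holomorphic map into $\overline V$, and it equals $h(z)$ on $K_0$. So the expression is defined and holomorphic. It lies over $b$, and it equals $h(z)$ when $b=g(z)$.

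Lift it to a holomorphic map $\Theta$ into $W^\circ$. After translating by a holomorphic $\mathbb C^q$-valued function of $(z,\xi)$, we have
$$\Theta(z,\xi,g(z))=\tilde h(z).$$
Each section $\Theta(z,\xi,\cdot)$ lies in a single $V_j\times\mathbb C^q\subset W_j$, so $\Theta$ is a $0$-family.

Now apply Lemma 12 $m$ times, with radii decreasing from $r$ but staying above $r'$. At the $j$-th step we eliminate $\xi_j$, taking $\zeta=z_j$ and
$$C=\{(z,\operatorname{Re}z_{j+1},\dots,\operatorname{Re}z_m):z\in K\}.$$
The result is an $m$-family $\Phi$, with parameter $z$ near $K$, such that $\Phi(z,g(z))=\tilde h(z)$. Let $\Phi'$ be given by $(b_m)$ over $B_{r'}$, and put
$$s(z,v)=\kappa\bigl(\Phi'(z,g(z),v)\bigr),\qquad v\in\mathbb C^d .$$
Since $\kappa$ is a submersion over the base on $W^\circ$, this is a dominating spray over $h$. ∎

## 14. Proper fibrations

To pass from the fibres to the map, we use the first half of the weak Oka property.

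**15. Lemma.** *A proper pointwise fibration $f:X\to Y$ is a submersion. If its fibres are Oka, then it is locally dominable.*

*Proof.* Take a coordinate ball $B$ in $Y$, centred at a given point $0$, and let $X_0=f^{-1}(0)$. This compact analytic set is triangulable. Apply the homotopy lifting property of $\mathcal O(B,X)\to\mathcal O(B,Y)$ to the constant maps with values in $X_0$. We obtain holomorphic maps $s_{x,t}:B\to X$, depending continuously on $(x,t)\in X_0\times[0,1]$, with
$$s_{x,0}\equiv x,\qquad f(s_{x,t}(b))=tb .$$

The self-map $x\mapsto s_{x,1}(0)$ of $X_0$ is homotopic to the identity. It cannot omit a smooth point $p$ of $X_0$, because the fundamental class of the irreducible component through $p$ has nonzero image in $H_*(X_0,X_0\setminus\{p\})$. Its image is closed, so it is surjective. Thus a local holomorphic section of $f$ passes through every point of $X_0$, and $f$ is a submersion.

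Suppose now that $X_0$ is Oka, of dimension $n$, and let $x\in X_0$. Choose $G_0:\mathbb C^n\to X_0$ with $G_0(0)=x$, locally biholomorphic at $0$. Regard $G_0$ as a map on $B\times\mathbb C^n$ that is independent of the first variable. Lift the path of maps $(b,v)\mapsto tb$ in $\mathcal O(B\times\mathbb C^n,Y)$ to a path $G_t$ in $\mathcal O(B\times\mathbb C^n,X)$ starting at $G_0$.

For small $t>0$, the map $G_t(0,\cdot):\mathbb C^n\to X_0$ is locally biholomorphic at a preimage of $x$. Then $(b,v)\mapsto G_t(b/t,v)$ is the required map over $tB$. ∎

Here is our main result.

**16. Theorem.** *For a proper holomorphic map $f:X\to Y$, the following are equivalent.*

1. *$f$ is Oka, that is, an intermediate fibration.*
2. *$f$ is weakly Oka, that is, a projective fibration.*
3. *$f$ is a pointwise fibration whose fibres have the basic Oka property.*
4. *$f$ is a locally dominable submersion.*

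*Proof.* Clearly (1) implies (2).

Assume (2). By Lemma 15, the fibres of $f$ are manifolds. Taking $S$ to be a point shows that $f$ is a Serre fibration. Hence, for any Stein manifold $S$, the two spaces in the definition of the weak Oka property are both Serre fibrations over $\mathcal O(S,Y)$. The weak equivalence between them restricts to a weak equivalence between their fibres over the constant map with value $y$. This restriction is the inclusion
$$\mathcal O(S,f^{-1}(y))\hookrightarrow\mathcal C(S,f^{-1}(y)),$$
so (3) holds.

If (3) holds, the fibres are Oka by Theorem 5, and (4) follows from Lemma 15. Finally, (4) implies (1) by Theorem 13. ∎

## 17. Properness is needed

The disc is weakly Oka but not Oka [L, §15]. So Theorem 5, and the implication from (2) to (1) in Theorem 16, fail without properness.

Theorem 13 fails as well, even though (A) holds for noncompact manifolds. Let $A_1=\{\operatorname{Re}b<1\}$ and $A_2=\{\operatorname{Re}b>-1\}$ in $\mathbb C$, and let $\mathbb D$ be the unit disc. Apply Section 6 with
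$$V=\mathbb C\times\mathbb D,\qquad V_j=A_j\times\mathbb D,\qquad E_j=A_j\times\mathbb C .$$
The resulting submersion $W\to\mathbb C$ is locally dominable. Lift the zero section of $V\to\mathbb C$ to a section $s$ of $W^\circ\to\mathbb C$. Let $\sigma:B\times\mathbb C^N\to W$ be any spray over $s$ on the disc $B=\{|b|<2\}$.

The open set $\sigma^{-1}(W_1)\subset(B\cap A_1)\times\mathbb C^N$ is pseudoconvex, because $W_1\cap W_2$ is Stein. It contains the zero section and every point with $\operatorname{Re}b<-1$. Its Hartogs radius in any direction of $\mathbb C^N$ has superharmonic logarithm and is infinite on an open set, hence everywhere. So $\sigma$ takes values in $W_1$ over $B\cap A_1$. In the same way, it takes values in $W_2$ over $B\cap A_2$.

Over $B\cap A_1\cap A_2$, the spray therefore has a coordinate with values in $\mathbb D$. By Liouville's theorem, it is not dominating. For an Oka map, approximating a local spray would produce a dominating one. Hence $W\to\mathbb C$ is not Oka.

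## 18. Final remarks

Theorem 16 says that, among proper holomorphic maps, adding the Stein inclusions to the projective cofibrations removes no fibrations. Condition (4) reduces the question of whether such a map is a fibration to the existence of one local family of entire maps at each point.

Two questions are not settled here. The first is whether every proper submersion with Oka fibres is an Oka map, that is, whether the pointwise fibration hypothesis in (3) can be weakened to $f$ being a submersion. By Theorem 16, this amounts to deforming a dominating map $\mathbb C^n\to f^{-1}(y)$ to the nearby fibres.

The second is the problem of Stein Oka realizations from [GKW]. The domain $Z$ of Proposition 4 has the approximation property only for sources of dimension $n$, less than half its own dimension, and we do not know whether it can be made Oka.
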